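\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{enumitem}
\usepackage{a4wide}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\diag}{diag}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Quantum Fourier transforms for unit groups of finite rings}
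\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Fourier transform of the unit group of any finite ring $A$ can be carried out, with error $\eps$ in operator norm, by a quantum circuit of size polynomial in $\log|A|$ and $\log(1/\eps)$. This covers $\GL(n,\ZZ/N\ZZ)$ for all $n$ and $N$ and the automorphism groups of all finite modules, although the irreducible representations of these groups have not been classified. We single out a class of characters for which Clifford theory never leads outside unit groups of rings, and use it to reduce the problem to general linear groups over finite fields. For those, multiplicity one for degenerate Whittaker models allows us to convert matrix coefficients into characters.
\end{abstract}

\maketitle

\section*{Introduction}

The Fourier transform of a finite group $G$ is the unitary change of basis in $\CC[G]$ from group elements to matrix coefficients of irreducible representations. A basic problem in quantum computation is to decide for which groups it can be implemented by a number of gates polynomial in $\log|G|$. For abelian groups this is possible \cite{Kit95}, and it underlies Shor's algorithms \cite{Sho97}. Beals \cite{Bea97} solved the problem for symmetric groups, and P\"uschel--R\"otteler--Beth \cite{PRB99} treated certain solvable groups by Clifford theory.

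Much less is known for matrix groups. Moore--Rockmore--Russell \cite{MRR06} extended the method of Beals to general chains of subgroups, at a cost polynomial in the largest index in the chain. For $\GL(n,\FF_q)$ with $q$ fixed this gives circuits of subexponential, but not of polynomial size. Recently Bruinsma--Posta--Stokvis--Grinko--Ozols \cite[Theorem 6.1]{BPSGO26} obtained circuits of size polynomial in $\log q$ and $\log(1/\eps)$ for $\GL(2,\FF_q)$. This is the closest earlier result.

For groups such as $\GL(n,\ZZ/p^r\ZZ)$ one meets two obstacles:
\begin{enumerate}[label=(\Roman*)]
\item There is no list of the irreducible representations. Their classification is regarded as a wild problem, and uniform constructions are available for special classes such as the regular representations (see \cite{AOPS10,SS17} and references therein).
\item Every chain of subgroups has steps of exponentially large index, so one cannot afford to run through the cosets.
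\end{enumerate}

In this paper we overcome both, for the unit group $A^\times$ of an arbitrary finite ring $A$. We prove the following:
\begin{itemize}
\item The group $A^\times$ has a quantum Fourier transform of size polynomial in $\log|A|$ and $\log(1/\eps)$, with error at most $\eps$ on every input state (see Theorem \ref{thm:Main}).
\item Every irreducible representation of $A^\times$ is built from one of a product of general linear groups over fields, by a twist, inductions from unit groups of subrings and tensor products with Weil representations (see Theorem \ref{thm:Structure}). There is no restriction on the characteristic, and all steps are effective (see Section \ref{sec:Reduction}).
\end{itemize}
Examples are $\GL(n,\ZZ/N\ZZ)$ and $\GL(n,\FF_q[X]/(X^r))$ with all parameters allowed to grow, their block triangular subgroups, and the automorphism group of any finite abelian group.

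To deal with (I) we work with characters $\theta$ of congruence subgroups satisfying $\theta(1+bx)=\theta(1+xb)$ for all $b$ in the ring, invertible or not. This relation is taken from the description of relative $K_1$ by Vaserstein and Swan \cite{Swa71}, and our manipulations with it are those familiar from Dennis--Stein symbols. The point is that its failure for an extension of $\theta$ is measured by a derivation, whose kernel is again a ring. The resulting recursion is in the spirit of Belitskii's algorithm for matrix problems \cite{Ser00} and of Halasi's theorem on algebra groups \cite{Hal04}. Wild orbit problems do occur in it. They are handled by the canonical forms of Qiao--Sun \cite{QS24}.

The recursion ends at groups $\GL(n,\FF_q)$, where (II) remains. Here the main tool is multiplicity one. Each irreducible representation has a one-dimensional space of degenerate Whittaker vectors of a certain type \cite{Zel81}. We move an arbitrary vector into this line without knowing the representation, and then turn the corresponding matrix coefficient into the character. The character is identified by means of Green's formula \cite{Gre55} and Jing's vertex operators \cite{Jin91}. Character transforms for symmetric groups were studied in \cite{BGHS25,RZ26}, and a resetting procedure along root subgroups is used for compact Lie groups in \cite{QFTU26}.

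We remark that we have not tried to optimize the degree of the polynomial bound, and that the other finite groups of Lie type are not covered.

\subsection*{Structure of the paper} Section \ref{sec:FT} fixes the model of computation and states the main theorem. The recursion for finite rings is developed in Section \ref{sec:Rings} and turned into a circuit in Section \ref{sec:Reduction}. Sections \ref{sec:Characters}, \ref{sec:Whittaker} and \ref{sec:GLn} supply the circuits for $\GL(n,\FF_q)$ needed at its end. Appendix \ref{app:Tools} lists the standard circuits and algorithms that we use.

\section{Fourier transforms and quantum circuits}\label{sec:FT}

We fix the notation and give a precise form of the main result.

\subsection{Matrix coefficients}

Let $G$ be a finite group. We give $\CC[G]$ the inner product for which $G$ is an orthonormal basis, and the antilinear involution with $g^*=g^{-1}$. Inner products are linear in the second variable. For a linear character $\chi$ of a subgroup $H$ put $e_\chi=|H|^{-1}\sum_h\overline{\chi(h)}h$, and write $e_H$ if $\chi$ is trivial. For an irreducible unitary representation $(\pi,V_\pi)$ of dimension $d_\pi$ let $z_\pi$ be its central idempotent and
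$$ [u,v]=\sqrt{d_\pi/|G|}\,\sum_{g\in G}\langle\pi(g)v,u\rangle\,g \qquad (u,v\in V_\pi). $$
Then $\|[u,v]\|=\|u\|\|v\|$, $[u,v]^*=[v,u]$ and $a[u,v]b^*=[\pi(a)u,\pi(b)v]$ for $a,b\in\CC[G]$.

A \emph{Fourier transform} of a two-sided ideal of $\CC[G]$ is a map of the form $[v_i,v_j]\mapsto\ket{\pi,i,j}$. Here $\pi$ runs through the representations belonging to the ideal, $(v_i)$ is an orthonormal basis of $V_\pi$, and $\pi,i,j$ are encoded as bit strings. Equivalently, if the $\ket{\pi,i,j}$ are viewed as matrix units, it is a unitary map which on each simple block is a positive multiple of a $*$-isomorphism. For the ideal $\CC[G]$ this is the usual map $g\mapsto\sum\sqrt{d_\pi/|G|}\,\pi(g)_{ij}\ket{\pi,i,j}$.

\subsection{Efficient maps}\label{sec:Efficient}

A finite ring $A$ is given by a decomposition of its additive group into cyclic groups and the products of their generators. The word \emph{polynomial} refers to $\log|A|$, and in Sections \ref{sec:Characters}--\ref{sec:GLn} to $n\log q$.

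We allow a \emph{setup}, independent of the precision. It consists of the primes $p$ dividing $|A|$, a primitive polynomial for each $\FF_{p^k}$ with $p^k\leq|A|$, and a seed for the Las Vegas algorithms of Section \ref{app:Algorithms}. Their inputs have polynomial length, so by repetition and a union bound almost every seed of a suitable polynomial length succeeds on all inputs at once. From now on these algorithms are therefore deterministic. By Shor's factoring algorithm, a quantum computer finds a setup in polynomial time with high probability.

A function on strings is called \emph{computable} if it can be evaluated in bounded-error quantum polynomial time, given the setup. An isometry $R$ from a subspace of a space of qubits to another such space is called \emph{efficient} if for each $\eps>0$ one can write down, in time polynomial in the size and in $\log(1/\eps)$, a circuit $C$ of one- and two-qubit gates with
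$$ \|C(v\otimes\ket{0})-Rv\otimes\ket{0}\|\leq\eps\|v\| \qquad \text{for all $v$ in the domain of $R$}. $$
Efficiency is preserved by inverses, complex conjugation and compositions of polynomially many maps. All our constructions are uniform in their discrete parameters, so they can be controlled by a register containing these parameters. A vector $v$ is \emph{preparable} if $1\mapsto v/\|v\|$ is efficient, and it can then also be erased. \emph{Measuring} an orthogonal decomposition $\bigoplus_x\calV_x$ always means applying the isometry $v\mapsto\ket{x}\otimes v$ $(v\in\calV_x)$.

If $R$ is efficient and acts on $\CC[G]$ and further registers, then its \emph{mirror image} $*\circ R\circ*$ is efficient, where $*$ acts on the further registers by complex conjugation. In this way a construction for the first entry of $[u,v]$ gives one for the second.

\subsection{The main theorem}

\begin{theorem}\label{thm:Main}
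For every finite ring $A$ the algebra $\CC[A^\times]$ has an efficient Fourier transform. The size of the circuits is bounded by a polynomial in $\log|A|$ and $\log(1/\eps)$ which does not depend on $A$.
\end{theorem}

Since $A$ is the product of its primary components, we may assume that $|A|$ is a power of a prime $p$.

\section{Tracial characters of finite rings}\label{sec:Rings}

In this section we describe the irreducible representations of $A^\times$ by a recursion over subrings of $A$.

\subsection{Tracial triples}

A \emph{tracial triple} $(B,I,\theta)$ consists of a subring $B\subseteq A$ containing $1$, a two-sided ideal $I$ of $B$ contained in its radical $J$, and a linear character $\theta$ of $1+I$ such that
\begin{equation}
 \theta(1+bx)=\theta(1+xb) \qquad \forall\,b\in B,\,x\in I.\label{eq:Tracial}
\end{equation}
Such a character is invariant under conjugation by $B^\times$, so $e_\theta\CC[B^\times]$ is a two-sided ideal of $\CC[B^\times]$. For the triple $(A,0,1)$ it equals $\CC[A^\times]$. We write $S=B/J$. This is a product of matrix algebras over finite fields.

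\subsection{The commutator pairing}

Suppose that $I\neq J$. Choose an ideal $I'\subseteq J$ such that $V=I'/I$ is a minimal ideal of $B/I$. Then $JI'+I'J\subseteq I$, the space $V$ is a simple $S$-bimodule, and $(1+I')/(1+I)\simeq V$. The character group $\widehat V$ is a simple bimodule under $(bfc)(x)=f(cxb)$. Put
$$ \{j,x\}=\theta(1+jx)\,\theta(1+xj)^{-1} \qquad (j\in J,\,x\in I'). $$
We will use the identities
\begin{align}
 (1+bx)(1+by)&=1+b(x+y+xby), & (1+xb)(1+yb)&=1+(x+y+xby)b,\label{eq:AddX}\\
 (1+bx)(1+cx)&=1+(b+c+bxc)x, & (1+xb)(1+xc)&=1+x(b+c+bxc).\label{eq:AddB}
\end{align}

\begin{lemma}\label{lem:Pairing}
The map $j\mapsto\{j,\cdot\}$ is a homomorphism of $B$-bimodules $J/I\to\widehat V$. The value of $\theta$ on the commutator $(1+j)(1+x)(1+j)^{-1}(1+x)^{-1}$ is $\{j,x\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:AddX} we have $\{j,x\}\{j,y\}=\{j,x+(1+xj)y\}$. If $y$ runs through $I$, then so does $(1+xj)y$, and $\{j,y\}=1$ by \eqref{eq:Tracial}. Hence $\{j,x\}$ depends only on $x$ modulo $I$. As $xjy\in I$ for $x,y\in I'$, it is a character in $x$. The same argument with \eqref{eq:AddB} shows that it is a character of $j\in J/I$. Since $xj,jx\in I$, condition \eqref{eq:Tracial} gives $\{jb,x\}=\{j,bx\}$ and $\{bj,x\}=\{j,xb\}$.

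For the last claim put $y=x(1+j)^{-1}$ and $j'=(1+y)^{-1}j$. Then
$$ (1+j)(1+x)(1+j)^{-1}=(1+y)(1+j'y), \qquad 1+x=(1+y)(1+yj'). $$
The value in question is therefore $\{j',y\}$, and $j'\equiv j$, $y\equiv x$ modulo $I$.
\end{proof}

Let $J_0\subseteq J$ be the ideal of all $j$ with $\{j,\cdot\}=1$, and let $H=(1+I')/\ker\theta$. This group is a central extension of $V$. Since $V$ is simple, the alternating pairing $\{\cdot,\cdot\}$ on $V\times V$ is either trivial or non-degenerate. We call these the \emph{abelian case} and the \emph{Heisenberg case}, and we call $I=J$ the \emph{terminal case}.

\subsection{The recursion}

\subsubsection{The abelian case}

Here $H$ is abelian. The set $\Omega$ of extensions of $\theta$ to $1+I'$ is a torsor under $\widehat V$, and $B^\times$ acts on it by conjugation.

\begin{lemma}\label{lem:Abelian}
For $\xi\in\Omega$ the set
$$ B_\xi=\{b\in B:\xi(1+bx)=\xi(1+xb)\ \forall\,x\in I'\} $$
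is a subring, $(B_\xi,I',\xi)$ is a tracial triple, and $B_\xi^\times$ is the stabilizer of $\xi$ in $B^\times$. If $J_0\neq J$, then $1+J$ acts transitively on $\Omega$. If $J_0=J$, then $B_{\xi_0}=B$ for some $\xi_0\in\Omega$.
\end{lemma}

\begin{proof}
Put $D(b)(x)=\xi(1+bx)\xi(1+xb)^{-1}$ for $b\in B$ and $x\in I'$. As in Lemma \ref{lem:Pairing}, the identities \eqref{eq:AddX} show that $D(b)\in\widehat V$. For $c\in I'$ we have $D(c)=\{c,\cdot\}=1$. By \eqref{eq:AddB}, $D(b)$ therefore depends only on $b$ modulo $I'$, and $D$ is additive. Inserting the factor $\xi(1+cxb)$ gives
$$ D(bc)(x)=D(b)(cx)\,D(c)(xb), $$
so $D:B\to\widehat V$ is a derivation. Its kernel $B_\xi$ is a subring with the nilpotent ideal $I'$. A unit $g$ lies in $B_\xi$ if and only if it fixes $\xi$, as one sees by replacing $x$ with $xg^{-1}$. By finiteness $B_\xi\cap B^\times=B_\xi^\times$.

By Lemma \ref{lem:Pairing}, $1+j$ acts on $\Omega$ as the translation by $\{j,\cdot\}^{-1}$. If $J_0\neq J$, these translations exhaust the simple bimodule $\widehat V$. If $J_0=J$, then $D$ factors through the separable $\FF_p$-algebra $S$ and is inner. Thus $D(b)(x)=f(bx-xb)$ for some $f\in\widehat V$, and we take $\xi_0=\xi f^{-1}$.
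\end{proof}

Choose a representative $\theta'$ in each orbit $O\subseteq\Omega$, and for $\xi\in O$ an element $g_\xi\in B^\times$ which carries $\xi$ to $\theta'$. We have $e_\theta=\sum_\xi e_\xi$, and $e_\xi ge_{\xi'}=0$ unless $g$ carries $\xi'$ to $\xi$. Hence
\begin{equation}
 e_\theta\CC[B^\times]\to\bigoplus_O\Mat_O(\CC)\otimes e_{\theta'}\CC[B_{\theta'}^\times], \qquad a\mapsto\sum_O\sum_{\xi,\xi'\in O}\ket{\theta',\xi,\xi'}\otimes g_\xi e_\xi ae_{\xi'}g_{\xi'}^{-1}\label{eq:IsoAbelian}
\end{equation}
is a unitary $*$-isomorphism.

\subsubsection{The Heisenberg case}

Here $H$ has a unique irreducible representation $\eta$ with central character $\theta$. Its dimension is $|V|^{1/2}$.

\begin{lemma}\label{lem:Complement}
The algebra $S$ acts on both sides of $V$ through one simple factor $\Mat_a(K)$, and $|K|\geq4$. There is a central element $z$ of $L=\GL(a,K)$ such that conjugation by $z$ fixes no non-zero vector of $V$. There is a subring $C\subseteq B$ with radical $J_0$ such that $B=C+I'$ and $C\cap I'=I$. The group $C^\times$ acts on $H$ through its quotient $L$.
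\end{lemma}

\begin{proof}
Let $e$ be the primitive central idempotent of $S$ with $Ve=V$. From $\{xe,y\}=\{x,ey\}$ we get $eV\neq0$. So $V$ is a simple bimodule over $eS=\Mat_a(K)$. It is therefore $\Mat_a(K)$, with the right action twisted by an automorphism $\phi$ of $K$. If $\phi$ were trivial, then $\{x,y\}=\{1,xy\}$ with $1\in V$ the identity matrix, and the character $\{1,\cdot\}$ would be trivial on all squares. The squares generate $\Mat_a(K)$ additively, as they include $c^2E_{kk}$ and the idempotents $E_{kk}+cE_{kl}$, $k\neq l$. This contradicts non-degeneracy. Hence $\phi\neq1$, and we take for $z$ a scalar not fixed by $\phi$.

The composition $V\to J/J_0\hookrightarrow\widehat V$ is bijective, so $J=I'+J_0$ and $I'\cap J_0=I$. Extend $z$ by $1$ in the other factors of $S$, lift it to $\tilde z\in B^\times$ and put
$$ C=\{b\in B:\tilde zb-b\tilde z\in J_0\}. $$
The derivation $b\mapsto\tilde zb-b\tilde z$ maps $B$ to $J$ and is bijective on $J/J_0\simeq V$. Thus $C$ is a subring with $C+J=B$ and $C\cap J=J_0$, which gives the stated properties.

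By Lemma \ref{lem:Pairing} the group $1+J_0$ acts trivially on $H$. For the other factors of $S^\times$ we use the following observation.
\begin{itemize}
\item[($\dagger$)] Let $z$ act on a central extension of a $z$-stable subquotient $V'$ of $V$, trivially on the central subgroup. An automorphism which commutes with $z$ and is trivial on this subgroup and on $V'$ is the identity.
\end{itemize}
Indeed, such an automorphism is given by a $z$-invariant homomorphism from $V'$ to the central subgroup, and $z-1$ is invertible on $V'$.
\end{proof}

The next lemma is a form of the existence of the Weil representation. We give a proof which includes $p=2$.

\begin{lemma}\label{lem:Weil}
There is a unitary representation $\omega$ of $L$ on the space of $\eta$ with $\omega(g)\eta(h)\omega(g)^{-1}=\eta(g\cdot h)$.
\end{lemma}

\begin{proof}
The relation defines a projective representation. Taking determinants shows that its cohomology class is killed by $\dim\eta$, a power of $p$. So it suffices to show that the class is trivial on the Sylow $p$-subgroup $N$ of upper unitriangular matrices.

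Let $V^+\subseteq V$ be the space of strictly upper triangular matrices. The entry $(k,l)$ pairs only with the entry $(l,k)$, so $V^+$ is isotropic and $(V^+)^\perp$ is the space of upper triangular matrices. The extensions of $\theta$ to the preimage of $V^+$ in $H$ form a torsor under the dual of $V^+$. Exactly one of them, say $\chi$, is fixed by $z$, and by uniqueness it is fixed by $N$. The $\chi$-eigenspace in $\eta$ is an irreducible representation of $H^\perp/\ker\chi$, where $H^\perp$ is the preimage of $(V^+)^\perp$. Now $N$ acts trivially on $(V^+)^\perp/V^+$, and hence on $H^\perp/\ker\chi$ by ($\dagger$). So $N$ acts on the eigenspace by scalars, and these trivialize the cocycle.
\end{proof}

We have $B^\times=(1+I')C^\times$ and $(1+I')\cap C^\times=1+I$, and $(C,I,\theta)$ is a tracial triple. The prescription
\begin{equation}
 e_\theta\CC[B^\times]\to\End(\eta)\otimes e_\theta\CC[C^\times], \qquad e_\theta hc\mapsto\eta(h)\omega(c)\otimes e_\theta c \qquad (h\in1+I',\,c\in C^\times)\label{eq:IsoHeisenberg}
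\end{equation}
is a well-defined $*$-homomorphism. If $h_v\in1+I'$ are representatives of the elements $v\in V$, then the $\eta(h_v)$ form an orthonormal basis of $\End(\eta)$ for the normalized trace. For this inner product \eqref{eq:IsoHeisenberg} is therefore unitary.

\subsubsection{The terminal case}

\begin{lemma}\label{lem:Terminal}
If $I=J$, then $\theta$ extends to a character $\tilde\theta$ of $B^\times$ of $p$-power order which is trivial on $1+ebe'$ for all $b\in B$ and all orthogonal idempotents $e,e'$.
\end{lemma}

\begin{proof}
The group $K_1(B,J)$ is the quotient of $1+J$ by the subgroup generated by all $(1+bx)(1+xb)^{-1}$ with $b\in B$, $x\in J$ (see \cite{Swa71} or \cite[Chapter 1]{Oli88}). So $\theta$ is a character of this $p$-group. Consider the exact sequence
$$ K_2(S)\to K_1(B,J)\to K_1(B)\to K_1(S). $$
Since $K_2$ of a finite field vanishes \cite{Mil71} and $K_1(S)$ has order prime to $p$, it identifies $K_1(B,J)$ with the Sylow $p$-subgroup of $K_1(B)$. Extend $\theta$ trivially on the complement and pull back to $B^\times$. Finally, $1+xy$ and $1+yx$ have the same class in $K_1(B)$, and $yx=0$ for $x=e$, $y=be'$.
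\end{proof}

Writing $\bar g$ for the image of $g$ in $S$, we obtain the $*$-isomorphism
\begin{equation}
 e_\theta\CC[B^\times]\to\CC[S^\times], \qquad e_\theta g\mapsto\tilde\theta(g)\bar g.\label{eq:IsoTerminal}
\end{equation}

\subsection{The irreducible representations}

Both \eqref{eq:IsoAbelian} and \eqref{eq:IsoHeisenberg} lead to triples with smaller $|B/I|$. Starting from $(A,0,1)$, every branch thus reaches the terminal case after at most $\log_p|A|$ steps. This proves:

\begin{theorem}\label{thm:Structure}
The irreducible representations of $A^\times$ are in bijection with the pairs consisting of a branch of the recursion and an irreducible representation of the group $S^\times=\prod_i\GL(a_i,K_i)$ at its end. The representation of $A^\times$ is obtained by inflating, twisting by $\tilde\theta$, and then inducing from $B_{\theta'}^\times$ to $B^\times$ at each abelian step and forming $hc\mapsto\eta(h)\omega(c)\otimes\tau(c)$ from a representation $\tau$ of $C^\times$ at each Heisenberg step.
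\end{theorem}

\section{Reduction to general linear groups}\label{sec:Reduction}

In this section we show that the recursion can be carried out by an efficient circuit.

\subsection{Storing a triple}

Subrings and ideals are stored as additive subgroups of $A$. The objects $J$, $S$, $I'$, $J_0$, $B_\xi$ and $C$ are computable by linear algebra and the algorithms in Section \ref{app:Algorithms}. Each abelian step adds elements $1+x_1,\ldots,1+x_m$ to a list of generators of $1+I$, where the $x_i$ represent a basis of $V$ over $\FF_p$. We store $\theta$ by its values on these generators, which are $|A|$-th roots of unity. Any element of $1+I$ can be written as a product of powers of the generators by linear algebra in the successive quotients, so $\theta$ is computable. The elements $\xi\in\Omega$ correspond to the solutions of $\xi(1+x_i)^p=\theta((1+x_i)^p)$. All these data have polynomial length, with a bound that does not depend on the step.

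\subsection{The circuits}

We check that suitable positive multiples of \eqref{eq:IsoAbelian}, \eqref{eq:IsoHeisenberg} and \eqref{eq:IsoTerminal} are efficient.

\subsubsection{The abelian case}

We first make $\theta'$ and $g_\xi$ computable functions of $\xi$. If $J_0\neq J$, fix any $\theta'\in\Omega$ and find $g_\xi\in1+J$ by linear algebra.

If $J_0=J$, we find $\xi_0$ by linear algebra and use it to identify $\Omega$ with $\widehat V$, on which $S^\times$ acts by conjugation. Let $M$ be the sum of the simple $S$-modules, each taken once. Then $S$ is the commutant in $\End_{\FF_p}(M)$ of a basis $\mathbf c$ of its centre. Moreover, $\End_{\FF_p}(M)$ is a faithful module over the semisimple algebra $S\otimes_{\FF_p}S^{\rm op}$. So it contains the bimodule $\widehat V$, and we fix an embedding. Given $f\in\widehat V$, compute the canonical form $(\mathbf c^\circ,f^\circ)=h(\mathbf c,f)h^{-1}$ of the tuple $(\mathbf c,f)$ under simultaneous conjugation. Then compute, from $\mathbf c^\circ$ and $\mathbf c$ alone, a matrix $h'$ with $h'\mathbf c^\circ h'^{-1}=\mathbf c$. The product $h'h$ lies in $S^\times$ and carries $f$ to $h'f^\circ h'^{-1}$, which depends only on the orbit of $f$. This element gives $\theta'$, and a lift of $h'h$ gives $g_\xi$.

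For a fixed $\xi_1\in\Omega$, left multiplication by $\xi_1(h_v)^{-1}h_v$ is an action of $V$ on $e_\theta\CC[B^\times]$. Its eigenspaces are the spaces $e_\xi\CC[B^\times]$, so we can measure $\xi$ by \ref{C2}. In the same way we measure $\xi'$ on the right. Computing $\theta'$ and multiplying by $g_\xi$ and $g_{\xi'}^{-1}$ yields \eqref{eq:IsoAbelian}.

\subsubsection{The Heisenberg case}

After choosing a symplectic basis of $V\simeq\FF_p^{2m}$ we realize $\eta$ on $\CC[\FF_p^m]$, with every $\eta(h)$ a computable multiple of a Pauli operator. By \ref{C4} we can compute for $g\in L$ a Clifford circuit $\tilde\omega(g)$ equal to $\omega(g)$ up to a phase. We have to determine these phases.

Let $g_0=\diag(\gamma,1,\ldots,1)$ with $\gamma$ a generator of $K^\times$. Gaussian elimination and a discrete logarithm express $g$ as a product of elementary matrices and a power $g_0^k$. Since $|K|>2$, an elementary matrix is the commutator of a diagonal and an elementary matrix. The value of $\omega$ on it is the commutator of the corresponding operators $\tilde\omega$, in which the phases cancel. Next, the scalars $\tilde\omega(g)\tilde\omega(g')\tilde\omega(gg')^{-1}$ are computable by \ref{C4}. Repeated squaring then gives the scalars $\beta_k$ with $\tilde\omega(g_0)^k=\beta_k\tilde\omega(g_0^k)$. Choose $\beta$ with $\beta^{|K|-1}=\tilde\omega(g_0)^{|K|-1}$. After twisting $\omega$ by a character of the determinant we have $\omega(g_0^k)=\beta^{-k}\beta_k\tilde\omega(g_0^k)$. Hence $\omega(g)$ is efficient, uniformly in $g$.

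To apply \eqref{eq:IsoHeisenberg}, use the bijection $h_vc\mapsto(v,c)$ from $B^\times$ to $V\times C^\times$. Then replace $\ket{v}$ by $p^{-m/2}\sum_{i,j}\eta(h_v)_{ij}\ket{i,j}$. This takes a phase, a Fourier transform on $\FF_p^m$ and an addition. Finally apply the transpose of $\omega(c)$ to the register $j$.

\subsubsection{The terminal case}

Lift the diagonal matrix units of $S$ to orthogonal idempotents $e_i\in B$. For $g\in B^\times$, Gaussian elimination gives a product $u$ of elements $1+e_ibe_j$, $i\neq j$, such that $ug$ is diagonal modulo $J$. Then $(ug)^k\in1+J$ for $k=\prod_i(|K_i|-1)$, and $\tilde\theta(g)^k=\theta((ug)^k)$ by Lemma \ref{lem:Terminal}. As $k$ is prime to $p$, this computes $\tilde\theta(g)$. Multiplying each basis vector $g$ by $\tilde\theta(g)$ turns $e_\theta g$ into $\tilde\theta(g)$ times the average over $g+J$. Erasing the uniform superposition over $J$ gives \eqref{eq:IsoTerminal}.

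\subsection{Conclusion}

We compose at most $\log_p|A|+1$ of these maps. Each is controlled by the representatives $\theta'$ recorded so far, which determine the current triple. The indices $\xi$ and $i$ become part of the row label, and $\xi'$ and $j$ part of the column label. The composition is unitary, and on each block it is a positive multiple of a $*$-isomorphism. Thus:

\begin{proposition}\label{prop:Reduction}
Theorem \ref{thm:Main} holds if $\CC[\GL(n,\FF_q)]$ has an efficient Fourier transform, uniformly in $n$ and $q$.
\end{proposition}

The construction below uses only the fields $\FF_{q^k}$ with $k\leq n$. These are covered by the setup, because $|S|\leq|A|$.

\section{The character transform for $\GL(n,\FF_q)$}\label{sec:Characters}

From now on $G=G_n=\GL(n,\FF_q)$. In this section we convert the label of a representation $\pi$ into the unit vector $Z_\pi=z_\pi/\|z_\pi\|$.

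\subsection{Green's description of the characters}\label{sec:Green}

We follow \cite[Chapters III and IV]{Mac95}. Let $\Lambda$ be the ring of symmetric functions, with power sums $p_k$. For $0\leq t<1$ let $\langle\cdot,\cdot\rangle_t$ be the inner product for which the monomials $\prod_kp_k^{j_k}$ are orthogonal with squared norm $\prod_kj_k!\,(k/(1-t^k))^{j_k}$. The Hall--Littlewood functions $P_\lambda=P_\lambda(t)$ are orthogonal, and
$$ \|P_\lambda\|_t^{-2}=b_\lambda=\prod_{r\geq1}\prod_{i=1}^{m_r(\lambda)}(1-t^i), $$
where $m_r(\lambda)$ is the number of parts equal to $r$. For $t=0$ they are the Schur functions $s_\lambda$.

Let $\calC$ be the sum over all $n\geq0$ of the spaces of class functions on $G_n$. It carries the usual inner product, and parabolic induction $\times$ makes it a commutative ring. It has two decompositions as an orthogonal tensor product of copies of $\Lambda$.
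\begin{enumerate}
\item The factors of the first are indexed by the monic irreducible polynomials $f\neq X$ over $\FF_q$, of degree $d(f)$. With $t_f=q^{-d(f)}$, the inner product on the factor $f$ in degree $m$ is $t_f^m\langle\cdot,\cdot\rangle_{t_f}$. The indicator function of the conjugacy class with elementary divisors $f^{\mu(f)_i}$ is a positive multiple of $\bigotimes_fP_{\mu(f)}(t_f)$.
\item The factors of the second are indexed by the Frobenius orbits $\varphi$ in the direct limit of the character groups of the $\FF_{q^k}^\times$. We call $\varphi$ a \emph{colour} and write $d(\varphi)$ for its cardinality. The inner product on each factor is $\langle\cdot,\cdot\rangle_0$. The irreducible characters of $G_n$ are the products $\bigotimes_\varphi s_{\lambda(\varphi)}$ with $\sum_\varphi d(\varphi)|\lambda(\varphi)|=n$.
\end{enumerate}
For $x\in\FF_{q^k}^\times$ with minimal polynomial $f$, let $\tilde p_k(x)$ be $p_{k/d(f)}$ in the factor $f$. For a character $\xi$ of $\FF_{q^k}^\times$ with orbit $\varphi$, let $\tilde p_k(\xi)$ be $p_{k/d(\varphi)}$ in the factor $\varphi$. The two decompositions are related by
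\begin{equation}
 \tilde p_k(\xi)=(-1)^{k-1}\sum_{x\in\FF_{q^k}^\times}\xi(x)\tilde p_k(x).\label{eq:Green}
\end{equation}
We label $\pi$ by its coloured diagrams $\lambda(\varphi)$. With $q_\varphi=q^{d(\varphi)}$ and hook lengths $h(x)$,
\begin{equation}
 d_\pi=\prod_{i=1}^n(q^i-1)\prod_\varphi\frac{q_\varphi^{\sum_i\binom{\lambda(\varphi)_i}{2}}}{\prod_{x\in\lambda(\varphi)}(q_\varphi^{h(x)}-1)}.\label{eq:Degree}
\end{equation}
In this convention the Steinberg representation is a single row, and the cuspidal representations are single boxes.

\subsection{Hall--Littlewood functions}

We store a symmetric function by its coordinates in the basis of normalized monomials in the power sums.

\begin{lemma}\label{lem:HL}
For $0\leq t\leq\frac12$ and $m\leq n$ the map $P_\lambda/\|P_\lambda\|_t\mapsto\ket{\lambda}$, $|\lambda|=m$, is efficient.
\end{lemma}

\begin{proof}
Jing's operators $H_r$ are defined by
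$$ H(u)=\sum_{r\in\ZZ}H_ru^r=\exp\Big(\sum_{k\geq1}\frac{1-t^k}{k}p_ku^k\Big)\exp\Big(-\sum_{k\geq1}u^{-k}\frac{\partial}{\partial p_k}\Big). $$
They satisfy $H_r(b_\mu P_\mu)=b_\lambda P_\lambda$ if $\lambda=(r,\mu)$ is a partition \cite{Jin91}. Taking adjoints gives
$$ \sum_ru^r(H_r^*F)(x_1,x_2,\ldots)=\exp\Big(-\sum_{k\geq1}\frac{1-t^k}{k}p_ku^{-k}\Big)F(u,x_1,x_2,\ldots). $$
By the branching rule \cite[III.5]{Mac95}, $P_\lambda(u,x_1,\ldots)$ has degree $\lambda_1$ in $u$ and leading coefficient $P_\mu$, where $\mu=(\lambda_2,\lambda_3,\ldots)$. Hence $H_r^*P_\lambda=0$ for $\lambda_1<r$, while for $\lambda_1=r$
\begin{equation}
 H_r^*P_\lambda=P_\mu, \qquad H_rH_r^*P_\lambda=(1-t^{m_r(\lambda)})P_\lambda.\label{eq:Jing}
\end{equation}

Put $c_k=\sqrt{(1-t^k)/k}$. Multiplication by $c_kp_k$ is a standard creation operator $a_k^*$, and $H(1)$ is the product of the operators
$$ e^{c_ka_k^*}e^{-c_ka_k}=e^{c_k^2/2}\,e^{c_k(a_k^*-a_k)}. $$
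The last exponential is unitary. Its compression to the span of $1,p_k,\ldots,p_k^m$ is therefore an explicit contraction of dimension $m+1$. Only the factors with $k\leq m$ affect matrix entries between degrees $\leq m$, and $\prod_{k\leq m}e^{c_k^2/2}\leq\sqrt{em}$. By \ref{C3}, the operator $(em)^{-1/2}H_r^*$ is encoded on the functions of any given degree $\leq m$.

For $r=m,m-1,\ldots,1$ apply Lemma \ref{lem:Polar} to this operator $m$ times in a row. The eigenvalue in \eqref{eq:Jing} is at least $\frac12$. So each application removes the first part of the current partition if this part equals $r$, and otherwise changes nothing. In the end the function is $1$, and the list of flags is an encoding of $\lambda$.
\end{proof}

\subsection{From classes to characters}

\begin{proposition}\label{prop:Characters}
The map $\ket{\pi}\mapsto Z_\pi$ is efficient.
\end{proposition}

\begin{proof}
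We identify a class function $F$ with $|G|^{-1/2}\sum_gF(g)g^{-1}$. This is isometric and takes the character of $\pi$ to $Z_\pi$. We construct the inverse of the required map in four steps.

First, Lemma \ref{lem:Orbit} replaces the normalized indicator function of a class by its label $\mu$. Normal forms and conjugating matrices are found by factoring the characteristic polynomial. The centralizers can be enumerated: an endomorphism of $\bigoplus_i\FF_q[X]/(f^{\mu_i})$ is invertible exactly when its diagonal blocks belonging to equal parts are invertible modulo $f$. So, as a set, a centralizer is a product of general linear groups and a vector space.

Second, we apply the inverse of Lemma \ref{lem:HL} for each $f$ that occurs. The class function is now expanded in normalized monomials in the $\tilde p_k(x)$.

Third, we pass to monomials in the $\tilde p_k(\xi)$. For a partition $\nu$ of $n$ let $T_\nu=\prod_i\FF_{q^{\nu_i}}^\times$, and let $W_\nu$ be the group generated by the Frobenius maps of the factors and the permutations of equal factors, regarded as the product of wreath products $\prod_k(\ZZ/k\ZZ)\wr S_{m_k(\nu)}$. The linear map $\CC[T_\nu]\to\calC$, $x\mapsto\prod_i\tilde p_{\nu_i}(x_i)$, matches the $W_\nu$-orbits with the monomials of type $\nu$. The image of $x$ has squared norm $|\mathrm{Stab}(x)|/|T_\nu|$. So on the $W_\nu$-invariant vectors the map is a multiple of an isometry, and this isometry takes normalized orbit sums to normalized monomials. By \eqref{eq:Green} it takes normalized orbit sums of characters of $T_\nu$ to normalized monomials in the $\tilde p_k(\xi)$, up to the sign $\prod_i(-1)^{\nu_i-1}$. The change of basis thus consists of Lemma \ref{lem:Orbit} for $T_\nu$, the Fourier transform of $T_\nu$, the inverse of Lemma \ref{lem:Orbit} for its character group, and this sign. The stabilizers are again products of wreath products and can be enumerated.

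Fourth, we apply Lemma \ref{lem:HL} with $t=0$ for each colour that occurs.
\end{proof}

\section{Degenerate Whittaker vectors}\label{sec:Whittaker}

In this section we show how to move any vector of a representation of $G$ to a distinguished line, and how to find out which representation it belongs to.

\subsection{Derivatives}

Fix a non-trivial character $\psi$ of $\FF_q$. For a composition $\alpha$ of $n$ let $U_\alpha$ be the unipotent radical of the corresponding upper block triangular subgroup. Let $e_\alpha$ be the idempotent of the character $u\mapsto\psi(\sum u_{i,i+1})$ of the upper unitriangular group, where the sum is over those $i$ for which $i$ and $i+1$ lie in the same block.

The Gelfand--Graev representation $\CC[G_k]e_{(k)}$ contains exactly those irreducible representations whose diagrams have at most one row, each of them once (see \cite{Zel81,Thi05}). These are called \emph{generic}. Write $\sigma\prec\pi$ if the diagrams of $\sigma$ are obtained from those of $\pi$ by removing a horizontal strip, possibly empty, in each colour. Put
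$$ \ell_k=e_{U_{k,n-k}}(e_{(k)}\otimes1), \qquad r_k=e_{U_{n-k,k}}(1\otimes e_{(k)}). $$
The idempotent $\ell_k$ commutes with the lower right block $G_{n-k}$, and $r_k$ with the upper left block $G_{n-k}$. Frobenius reciprocity and Pieri's rule give the multiplicity-free decompositions
\begin{equation}
 \ell_kV_\pi\simeq r_kV_\pi\simeq\bigoplus_{\sigma\in\widehat G_{n-k},\ \sigma\prec\pi}V_\sigma.\label{eq:Derivative}
\end{equation}
The largest $k$ for which this space is non-zero is $k(\pi)=\sum_\varphi d(\varphi)\lambda(\varphi)_1$. For this $k$ it is the irreducible representation $\pi^-$ obtained by deleting all first rows. Let $\alpha(\pi)=(k(\pi),k(\pi^-),\ldots)$. By induction $e_{\alpha(\pi)}V_\pi$ is a line. We fix a unit vector $w_\pi$ in it and put $\calJ_\pi=[w_\pi,w_\pi]$. This is a positive multiple of the idempotent $j_\pi=z_\pi e_{\alpha(\pi)}$.

\subsection{The Kirillov decomposition}

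By a \emph{module} we mean a space $\calV=\CC[G_{n'}]$, with $n'\geq n$ of polynomial size, on which $G$ acts by left multiplication as a diagonal block. We write $\calV=\bigoplus_\pi V_\pi\otimes M_\pi$.

\begin{lemma}\label{lem:Kirillov}
Let $X_k=\prod_{j=1}^{k-1}(\FF_q^{n-j}\setminus\{0\})$. There are computable elements $g_x\in G$, $x\in X_k$, such that
$$ \calK:\calV\to\bigoplus_{k=1}^n\CC[X_k]\otimes\ell_k\calV, \qquad v\mapsto\sum_{k,x}\ket{k,x}\otimes\ell_kg_xv $$
is unitary and efficient. The same holds for $r_k$ in place of $\ell_k$, with other elements $g'_x$.
\end{lemma}

\begin{proof}
Let $Y_j\simeq\FF_q^{n-j}$ be the group of unitriangular matrices whose off-diagonal entries lie in row $j$. Before step $j$, the vector lies in the subspace on which $Y_i$ acts by $\psi(u_{i,i+1})$ for all $i<j$. This subspace is stable under $Y_j$ and the lower right block $G_{n-j}$. Measure the character $x_j\in\FF_q^{n-j}$ of $Y_j$. If $x_j=0$, the vector lies in $\ell_j\calV$ and we stop. Otherwise apply an element of $G_{n-j}$, computed from $x_j$, which maps the $x_j$-eigenspace onto the eigenspace of $\psi(u_{j,j+1})$. Let $g_x$ be the product of the elements applied. For $r_k$ use the columns, starting from the right.
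\end{proof}

In particular, the orthogonal projection $\Pi_k=\sum_{x\in X_k}g_x^{-1}\ell_kg_x$ is encoded. It vanishes on $V_\pi$ for $k>k(\pi)$. For $k=k(\pi)$ it covers a large part of $V_\pi$:

\begin{lemma}\label{lem:Dominant}
The number $\delta_\pi=\dim(\Pi_{k(\pi)}V_\pi)/d_\pi$ is at least $e^{-11}/n$.
\end{lemma}

\begin{proof}
The hook lengths in the first row of $\lambda$ are distinct, and their sum is $|\lambda|+\binom{\lambda_1}{2}$. Hence \eqref{eq:Degree} gives
$$ \delta_\pi=\frac{|X_{k(\pi)}|\,d_{\pi^-}}{d_\pi}=\frac{q^n}{q^n-1}\prod_\varphi\prod_{x\text{ in the first row}}(1-q_\varphi^{-h(x)}). $$
A factor $1-q^{-j}$ can occur only for $j\leq n$, and at most once for each colour with $d(\varphi)\mid j$. There are at most $(q^j-1)/j+2q^{j/2}$ such colours. Since $-\log(1-q^{-j})\leq1/(q^j-1)$, we obtain $-\log\delta_\pi\leq\sum_{j\leq n}(j^{-1}+4\cdot2^{-j/2})\leq\log n+11$.
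\end{proof}

\subsection{Resetting a representation}

\begin{proposition}\label{prop:Reset}
There are isometries $\iota_\pi$ from the $V_\pi$ to a register of polynomial size, independent of the module, such that
$$ v\otimes m\mapsto\iota_\pi(v)\otimes(w_\pi\otimes m) \qquad (\pi\in\widehat G,\,v\in V_\pi,\,m\in M_\pi) $$
is efficient on all of $\calV$. The composition $\alpha(\pi)$ can be read off from this register.
\end{proposition}

\begin{proof}
The operator $R_kv=|G|^{-1/2}\sum_g\ket{g}\otimes\Pi_kgv$ is encoded, and $R_k^*R_k$ is the average of the conjugates of $\Pi_k$. By Schur's lemma it acts on $V_\pi$ by $0$ if $k>k(\pi)$ and by $\delta_\pi$ if $k=k(\pi)$. By Lemma \ref{lem:Dominant} we may apply Lemma \ref{lem:Polar} to $R_n,R_{n-1},\ldots$ until a flag equals $1$. Followed by $\calK$, this gives
$$ v\otimes m\mapsto(\delta_\pi|G|)^{-1/2}\sum_{g,x}\ket{k,g,x}\otimes(\ell_kg_xgv\otimes m), \qquad k=k(\pi). $$
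The vectors $\ell_kg_xgv$ lie in $\ell_kV_\pi\simeq V_{\pi^-}$, and we continue with the lower right block $G_{n-k}$. After at most $n$ rounds we arrive in the line $e_{\alpha(\pi)}V_\pi$.
\end{proof}

\subsection{Relation between characters and Whittaker vectors}

\begin{proposition}\label{prop:Bessel}
The map $Z_\pi\mapsto\ket{\alpha(\pi)}\otimes\calJ_\pi$ is efficient on the centre of $\CC[G]$.
\end{proposition}

\begin{proof}
Let $R_k$ now be the average over conjugation by $G$, followed by left multiplication by $\Pi_k$. Then $R_k^*R_kZ_\pi$ is $0$ for $k>k(\pi)$ and $\delta_\pi Z_\pi$ for $k=k(\pi)$. As before we obtain $k=k(\pi)$ and the vector $\delta_\pi^{-1/2}\Pi_kZ_\pi$. Since $Z_\pi$ is central, $\calK$ maps this vector to $\delta_\pi^{-1/2}\sum_x\ket{k,x}\otimes\ell_kZ_\pi g_x$. Multiply on the right by $g_x^{-1}$, and erase the uniform superposition over $X_k$ and the second copy of $k$. There remains a positive multiple of $\sum_i[u_i,u_i]$, with $(u_i)$ an orthonormal basis of $\ell_kV_\pi$. Under left and right multiplication by $G_{n-k}$ this vector behaves like $Z_{\pi^-}$, so we can repeat the procedure.
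\end{proof}

\begin{corollary}\label{cor:Measure}
The vector $\calJ_\pi$ is preparable from the label of $\pi$. The decomposition $\calV=\bigoplus_\pi V_\pi\otimes M_\pi$ can be measured efficiently, and in particular $z_\pi$ is encoded.
\end{corollary}

\begin{proof}
The first claim follows from Propositions \ref{prop:Characters} and \ref{prop:Bessel}. On $\CC[G]$, Proposition \ref{prop:Reset} and its mirror image give
$$ [u,v]\mapsto\iota_\pi(u)\otimes\overline{\iota_\pi(v)}\otimes\calJ_\pi. $$
Copy $\alpha(\pi)$, apply the inverses of Propositions \ref{prop:Bessel} and \ref{prop:Characters} to obtain $\ket{\pi}$, copy this label, and undo the previous steps. A general module is embedded into $\CC[G]\otimes\calV$ by $v\mapsto|G|^{-1/2}\sum_gg\otimes g^{-1}v$, as in generalized phase estimation \cite{BCH06}. This map intertwines the action on $\calV$ with left multiplication on the first factor.
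\end{proof}

\section{The Fourier transform for $\GL(n,\FF_q)$}\label{sec:GLn}

It remains to produce a labelled basis of $V_\pi$. For this we have to reach all summands in \eqref{eq:Derivative}, including those which make up an exponentially small part of $V_\pi$.

\subsection{Transfers}

For unit vectors $y,y'\in V_\pi$ we write $y\sim y'$ if there is a scalar $c$ such that $y\otimes m\mapsto c\,y'\otimes m$ is efficient in every module. The circuit may use $\pi$ and the labels which specify $y$ and $y'$. The relation is symmetric, and it is transitive along chains of polynomial length.

\begin{lemma}\label{lem:Swap}
If a non-zero multiple of $[y,w_\pi]$ is preparable, then $w_\pi\sim y$.
\end{lemma}

\begin{proof}
Absorbing a phase into $y$, prepare $[y,w_\pi]$ next to the given vector $w_\pi\otimes m$. Apply Proposition \ref{prop:Reset} to both, exchange the registers $\iota_\pi(w_\pi)$ and $\iota_\pi(y)$, and apply the inverse maps. The result is $(y\otimes m)\otimes\calJ_\pi$, and $\calJ_\pi$ can be erased.
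\end{proof}

\subsection{Whittaker vectors of derivatives}

For $\sigma\prec\pi$ with $\sigma\in\widehat G_{n-k}$ let $w_{\pi,\sigma}$ be the vector $w_\sigma$ in the copy of $V_\sigma$ in $r_kV_\pi$. It is defined up to a phase. Let $\kappa\in\widehat G_k$ be the generic representation with as many boxes of each colour as $\pi/\sigma$. By Pieri's rule $\sigma\otimes\kappa$ occurs once in the $U_{n-k,k}$-invariants of $V_\pi$, and $w_{\pi,\sigma}$ is the vector $w_\sigma\otimes w_\kappa$ in this copy.

\begin{proposition}\label{prop:Transfer}
We have $w_\pi\sim w_{\pi,\sigma}$ for all $\sigma\prec\pi$.
\end{proposition}

For $k=0$ and $k=n$ there is nothing to prove. Otherwise we distinguish three cases.

\subsubsection{The case where $\pi/\sigma$ lies in the first rows}\label{sec:Case1}

Here $\alpha(\pi)$ is obtained from $\alpha(\sigma)$ by adding $k$ to the first entry. Put
$$ f=e_{U_{n-k,k}}(j_\sigma\otimes j_\kappa), \qquad g=\begin{pmatrix}0&1_{n-k}\\1_k&0\end{pmatrix}. $$
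The idempotent $f$ is non-zero only on the constituents $\pi'$ of $\sigma\times\kappa$. All of these except $\pi$ have $k(\pi')<k(\pi)$ and are killed by $e_{\alpha(\pi)}$. Hence $f\CC[G]e_{\alpha(\pi)}$ is one-dimensional and spanned by $[w_{\pi,\sigma},w_\pi]$.

We exhibit an explicit element of this line. Write $e_{\alpha(\pi)}=(e_{(k)}\otimes e_{\alpha(\sigma)})e'$, where $e'$ is the idempotent of the character $\psi(u_{k,k+1})$ of $U_{k,n-k}$. Since $g$ exchanges the two diagonal blocks, we have $fge_{\alpha(\pi)}=fge'$. The map
$$ U_{n-k,k}\times G_{n-k}\times G_k\times U_{k,n-k}\to G, \qquad (u,a,b,u')\mapsto u\diag(a,b)gu' $$
is injective and is inverted by block Gaussian elimination. Up to a positive factor, $fge'$ is the image of $e_{U_{n-k,k}}\otimes\calJ_\sigma\otimes\calJ_\kappa\otimes e'$. So it is non-zero and preparable, and Lemma \ref{lem:Swap} applies.

\subsubsection{The case where $\pi/\sigma$ is a single box}\label{sec:Case2}

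Suppose that the box lies in row $i$. Let $\pi^\flat$ and $\sigma^\flat$ be obtained by deleting the first $i-1$ rows in every colour. The first $i-1$ entries of $\alpha(\pi)$ and $\alpha(\sigma)$ agree. The product of the corresponding idempotents $\ell$ cuts out a copy of $V_{\pi^\flat}$ in $V_\pi$, for a lower right block of $G$. It also cuts out $\sigma^\flat\otimes\kappa$ from the copy of $\sigma\otimes\kappa$. Hence $w_\pi$ and $w_{\pi,\sigma}$ are the vectors $w_{\pi^\flat}$ and $w_{\pi^\flat,\sigma^\flat}$ in this copy of $V_{\pi^\flat}$, and we are in the previous case.

\subsubsection{The general case}

Suppose that $\pi/\sigma$ has at least two boxes. Choose a colour $\varphi$ occurring in it and let $a$ be the leftmost box of this colour in $\pi/\sigma$. Adding $a$ to $\sigma$ gives $\tau$ with $\sigma\prec\tau\prec\pi$. By induction it suffices to show that $w_{\pi,\tau}\sim w_{\pi,\sigma}$; altogether at most $n$ such steps are composed.

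Let $\rho\in\widehat G_d$ be the single box of colour $\varphi$, and let $\kappa'$ be obtained from $\kappa$ by removing one box of this colour. Section \ref{sec:Case2}, applied to the copy of $\tau$, gives $w_{\pi,\tau}\sim y$, where $y$ is the vector $w_{\tau,\sigma}\otimes w_{\kappa'}$ in $\tau\otimes\kappa'$. Section \ref{sec:Case1}, applied to the copy of $\kappa$, gives $w_{\pi,\sigma}\sim y'$, where $y'$ is the vector $w_\sigma\otimes w_{\kappa,\rho}$ in $\sigma\otimes\kappa$. Let
$$ P=e_{U_{n-k,d,k-d}}(j_\sigma\otimes j_\rho\otimes j_{\kappa'}). $$
Then $Pz_\tau$ and $Pz_\kappa$ act on $V_\pi$ as the orthogonal projections onto $\CC y$ and $\CC y'$. Here $z_\tau$ belongs to the upper left and $z_\kappa$ to the lower right block. Both projections are encoded by Corollary \ref{cor:Measure}. In view of the next lemma, Lemma \ref{lem:Polar} applied to their product shows that $y\sim y'$. This proves Proposition \ref{prop:Transfer}.

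\begin{lemma}
We have $|\langle y,y'\rangle|^2\geq\frac12$.
\end{lemma}

\begin{proof}
The left hand side is the trace of $z_\tau z_\kappa$ on $PV_\pi\simeq\Hom_G(\sigma\times\rho\times\kappa',\pi)$. So it is the trace, on the multiplicity space of $\pi$, of the product of two idempotent endomorphisms of $\sigma\times\rho\times\kappa'$. They are induced from the projections of $\sigma\times\rho$ onto $\tau$ and of $\rho\times\kappa'$ onto $\kappa$.

Write $\sigma=\sigma_1\times\sigma_0$ and $\kappa'=\kappa'_0\times\kappa'_1$, where the index $0$ denotes the part of colour $\varphi$. Both idempotents are induced from the corresponding ones for $\sigma_0\times\rho\times\kappa'_0$. For an irreducible $\pi'$ of colour $\varphi$, the representation $\pi$ occurs in $\sigma_1\times\pi'\times\kappa'_1$ only if $\pi'=\pi_0$, and then once. We may therefore assume that $\varphi$ is the only colour. Let $\lambda$ and $\mu$ be the diagrams of $\pi$ and $\sigma$, and put $m=|\lambda|$, $s=|\lambda/\mu|$ and $t=q^{-d}$.

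Let $T$ be the endomorphism of $\rho\times\rho$ equal to $t$ on the generic constituent and to $-1$ on the other one. The operators induced by $T$ on adjacent factors identify $\End(\rho^{\times m})$ with the Iwahori--Hecke algebra $\calH_m(t)$; see \cite{HL80} or \cite[Chapter 2]{BDK01}, where the generator is $-t^{-1}T$. The module $\Hom(\pi,\rho^{\times m})$ is the simple $\calH_m(t)$-module labelled by $\lambda$. This is clear for $m\leq2$ and follows in general from the branching rules, because a partition of $m\geq3$ is determined by the partitions obtained from it by removing a box.

Applying a primitive idempotent of type $\mu$ on the first $|\mu|$ factors, we obtain the module of the skew shape $\lambda/\mu$ for $\calH_s(t)$, with generators $T_1,\ldots,T_{s-1}$. It has an orthonormal basis indexed by the standard tableaux, in which the $T_i$ are symmetric \cite{Wen88}. If $c_i$ is the content of the box containing $i$, then the diagonal entry of $T_i$ is
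\begin{equation}
 \frac{1-t}{t^{c_i-c_{i+1}}-1},\label{eq:Seminormal}
\end{equation}
and the only other entry in its column belongs to the tableau with $i$ and $i+1$ exchanged.

Let $E$ and $E'$ be the projections onto the joint $t$-eigenspaces of $T_1,\ldots,T_{s-1}$ and of $T_2,\ldots,T_{s-1}$. The multiplicity space is the image of $E'$. On it, our two idempotents act as $E$ and as the projection onto the tableaux with $1$ in the box $a$. The image of the latter is spanned by a unit vector $v$, and the trace in question is $\langle v,Ev\rangle$. With $[s]=1+t+\cdots+t^{s-1}$ we have
$$ E=[s]^{-1}(1+T_1+T_2T_1+\cdots+T_{s-1}\cdots T_1)E', $$
and hence $E=E'E=[s]^{-1}E'(1+[s-1]T_1)E'$. Exchanging $1$ and $2$ moves $1$ out of $a$, so only diagonal entries contribute to $\langle v,T_1v\rangle$. As $a$ is the leftmost box of a horizontal strip, we have $c_1<c_2$, and these entries are positive by \eqref{eq:Seminormal}. Thus $\langle v,Ev\rangle\geq[s]^{-1}\geq1-t\geq\frac12$.
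\end{proof}

\subsection{The Gelfand--Tsetlin basis}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
By Proposition \ref{prop:Reduction} it suffices to treat $G=\GL(n,\FF_q)$. By Lemma \ref{lem:Kirillov} and \eqref{eq:Derivative}, $V_\pi$ is the orthogonal sum of the spaces $(g'_x)^{-1}V_\sigma$, where $V_\sigma\subseteq r_kV_\pi$, $k\geq1$ and $x\in X_k$. Iterating, we decompose $V_\pi$ into orthogonal lines. They are labelled by the sequences
$$ i=(\sigma_1,x_1,\ldots,\sigma_l,x_l), \qquad \pi\succ\sigma_1\succ\cdots\succ\sigma_l=\emptyset, $$
with strictly decreasing ranks. The label $i$ can be measured: alternate Lemma \ref{lem:Kirillov} with Corollary \ref{cor:Measure}, copy the outcomes and undo these steps. Using also the mirror image, we see that
\begin{equation}
 [v_i,v_j]\mapsto\ket{\pi,i,j}\otimes[v_i,v_j]\label{eq:MeasureAll}
\end{equation}
is efficient for any choice of unit vectors $v_i$ in these lines.

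On the other hand, apply Proposition \ref{prop:Transfer} successively to $\pi\succ\sigma_1$, $\sigma_1\succ\sigma_2,\ldots$, and then multiply by $(g'_{x_l})^{-1},\ldots,(g'_{x_1})^{-1}$. This is an efficient map $w_\pi\otimes m\mapsto v_i\otimes m$ for a certain unit vector $v_i$ in the line $i$, which we take as our basis vector. Starting from $\ket{\pi,i,j}$, prepare $\calJ_\pi$, apply this map for $i$, and apply its mirror image for $j$. The result is $\ket{\pi,i,j}\otimes[v_i,v_j]$. The inverse of \eqref{eq:MeasureAll} erases the labels. So $\ket{\pi,i,j}\mapsto[v_i,v_j]$ is efficient, and its inverse is a Fourier transform.
\end{proof}

\appendix

\section{Standard circuits and algorithms}\label{app:Tools}

This appendix contains the general tools used above.

\subsection{Circuits}

A contraction $R$ is called \emph{encoded} if for every $\eps$ it is within $\eps$ of a corner of a circuit, obtained by fixing some input and output qubits to $0$. The circuit is subject to the same bounds as in Section \ref{sec:Efficient}. A set can be \emph{enumerated} if it has a bijection with an interval of integers which is computable in both directions.

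\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} Bijections computable in both directions, and multiplications by computable phases, are efficient. This includes discrete logarithms in finite fields \cite{Sho97}. The uniform superposition over a set that can be enumerated is preparable. The group $\GL(n,\FF_q)$ is enumerated row by row.
\item\label{C2} The Fourier transform of a product of cyclic groups is efficient \cite{Kit95}. If such a group acts efficiently, controlled by the group element, then its eigenspace decomposition can be measured.
\item\label{C3} A contraction of polynomial dimension with computable entries is encoded. So are products and tensor products of polynomially many encoded operators, averages of efficient unitaries over a set that can be enumerated, and the projections of a decomposition that can be measured (see \cite{GSLW19}).
\item\label{C4} A unitary operator on $\CC[\FF_p^m]$ normalizing the Pauli operators up to phases is, up to a phase, a \emph{Clifford circuit}. This is a product of polynomially many Pauli operators, linear substitutions, quadratic phases and Fourier transforms, and it is computable from the action on the Pauli operators \cite{HDM05}. The matrix entries of a Clifford circuit are quadratic Gauss sums up to normalization, and can be evaluated exactly in polynomial time \cite{CCLL10}.
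\end{enumerate}

The following consequence of the singular value transformation of Gily\'en--Su--Low--Wiebe \cite{GSLW19} is used throughout. We write $|R|=(R^*R)^{1/2}$.

\begin{lemma}\label{lem:Polar}
Let $R$ be encoded and let $\delta^{-1}$ be polynomially bounded. The map which sends $v\in\ker R$ to $\ket{0}\otimes v$, and an eigenvector $v$ of $|R|$ with eigenvalue $\lambda\geq\delta$ to $\ket{1}\otimes\lambda^{-1}Rv$, is efficient on the span of these vectors.
\end{lemma}

We call the additional qubit the \emph{flag}.

\begin{proof}
By \cite{GSLW19} there is an odd real polynomial $F$ of degree $O(\delta^{-1}\log(1/\eps))$ with $|F|\leq1$ on $[-1,1]$ and $F\geq1-\eps^2$ on $[\delta,1]$, and the operator obtained by applying $F$ to the singular values of $R$ is encoded. Run the encoding circuit, set the flag if the auxiliary qubits are all $0$, and run the circuit backwards if the flag is not set. A vector in the kernel is restored, because $F(0)=0$. On the other vectors the corner is within $O(\eps^2)$ of the required isometry, so the remaining part of the output has norm $O(\eps)$.
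\end{proof}

\begin{lemma}\label{lem:Orbit}
Let a finite group $W$ act computably on a set of strings. Suppose that from $y$ one can compute a representative $x$ depending only on the orbit of $y$, and an element $h_y$ with $h_yx=y$. Suppose also that $W$ and the stabilizers of the representatives can be enumerated. Then $\ket{x}\mapsto|Wx|^{-1/2}\sum_{y\in Wx}\ket{y}$ is efficient.
\end{lemma}

\begin{proof}
Prepare the uniform superposition over $h\in W$ and apply the bijection $(x,h)\mapsto(hx,h_{hx}^{-1}h)$. The second register then holds the uniform superposition over the stabilizer of $x$. It can be erased, since $x$ is computable from the first register.
\end{proof}

\subsection{Algorithms for finite algebras}\label{app:Algorithms}

The following tasks have Las Vegas algorithms whose running time is polynomial in the dimensions and in $\log p$:
\begin{enumerate}
\item factoring polynomials over finite fields; finding the radical of an $\FF_p$-algebra, an isomorphism of its semisimple quotient with a product of matrix algebras, and a simple submodule of a module \cite{Ron90};
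\item finding a matrix that conjugates one tuple of matrices over $\FF_p$ into another, if there is one \cite{CIK97};
\item finding a canonical form of a tuple of matrices over $\FF_p$ under simultaneous conjugation, that is, a conjugate tuple depending only on the conjugacy class \cite{QS24}.
\end{enumerate}
For a ring $B$ of $p$-power order, $J$ is the preimage of the radical of $B/pB$. A minimal ideal $I'/I$ is found as a simple sub-bimodule of the two-sided annihilator of $J$ in $J/I$.

\end{document}
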